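\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dg}{\operatorname{deg}^{+}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{problem}{Problem}

\begin{document}

\title[Rigidity of automorphisms of threefolds]{Rigidity of cohomologically hyperbolic automorphisms of projective threefolds}
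\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an automorphism of a smooth complex projective threefold whose two dynamical degrees are different. We show that $f$ is a Kummer example: contracting its periodic curves and surfaces yields a cyclic quotient of an abelian threefold, and $f$ comes from an affine Anosov automorphism. In particular, the measure of maximal entropy is absolutely continuous and its Lyapunov exponents are determined by the action on cohomology. For these maps this solves the classification problem raised by the examples of Oguiso and Truong, and answers a question of Cantat on Kummer rigidity. We also classify projective threefolds with a $\Z^2$-action of positive entropy.
\end{abstract}

\maketitle

%----------------------------------------------------------
\section{Introduction}
%----------------------------------------------------------

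By the theorems of M.~Gromov \cite{Gromov} and Y.~Yomdin \cite{Yomdin}, the topological entropy of an automorphism of a complex projective manifold is the logarithm of its spectral radius on cohomology. The simplest examples with positive entropy are linear automorphisms of abelian varieties. Dividing by a finite group and resolving the singularities, one obtains the \emph{Kummer examples}. On surfaces there are many others, carried by K3, Enriques and rational surfaces \cite{CantatSurvey}. Their Lyapunov exponents are in general not determined by cohomology.

In dimension three very few examples have been found, apart from those that preserve a fibration. K.~Oguiso and T.~T.~Truong \cite{OT} gave the first rational and Calabi--Yau threefolds with an automorphism of positive entropy that preserves no fibration. These are Kummer examples, and the absence of fibrations follows from the inequality $d_1\neq d_2$ between the dynamical degrees. An automorphism with $d_1\ne d_2$ is called cohomologically hyperbolic. The search for further examples is discussed in the ICM lectures of Oguiso \cite{OguisoICM} and S.~Cantat \cite{CantatICM}, and by J.~Lesieutre \cite{Lesieutre}. We consider it in the following form.

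\begin{problem}\label{p.class}
Which smooth projective threefolds carry a cohomologically hyperbolic automorphism? Is there such an automorphism that is not a Kummer example?
\end{problem}

A second problem concerns ergodic properties.

\begin{problem}[\cite{CantatICM}]\label{p.kummer} (Kummer rigidity)
Suppose that the measure of maximal entropy of an automorphism with positive entropy is absolutely continuous. Is the automorphism a Kummer example?
\end{problem}

The answer to Problem \ref{p.kummer} is yes for surfaces, by Cantat--Dupont \cite{CD} and Filip--Tosatti \cite{FT}, and for projective hyperk\"ahler manifolds, by Jang \cite{Jang}.

We solve Problem \ref{p.class}: \emph{every} cohomologically hyperbolic automorphism of a projective threefold is a Kummer example. For these maps Problem \ref{p.kummer} therefore has a positive answer, and its hypothesis is automatic. We prove nothing about the case $d_1=d_2$.

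A related comparison of growth rates appears in the work of J.~S.~Costa and A.~Tahzibi \cite{CT} on derived from Anosov diffeomorphisms, which builds on \cite{Saghin}. They bound Lyapunov exponents by those of the linearization. A closed form that is non-degenerate along the invariant directions forces volumes to grow at the rate prescribed by cohomology, and any competing exponential rate gives a contradiction. Here no linearization is given, and we construct one. Comparing growth rates, we first find a closed form, non-degenerate outside the periodic subvarieties, whose class $H$ lies in the hyperbolic part of the cohomology. The Chern classes do not grow under iteration, so they vanish against $H$. A second comparison of rates shows that the tangent bundle is semistable. If it were stable, all Lyapunov exponents would be equal. So it has a subsheaf of degree zero, and this leads to the abelian variety.

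The closest earlier results need either a large group or uniform hyperbolicity. Cantat and Zeghib \cite{CZ} obtain Kummer examples from actions of higher rank lattices. D.-Q.~Zhang \cite{DQZhang} does so for abelian groups of maximal rank, under extra hypotheses when the variety is rationally connected. Both construct a nef and big class that kills the Chern classes, and we borrow this idea. Holomorphic Anosov diffeomorphisms of threefolds are linear, by Ghys \cite{Ghys} and J.~Zhang \cite{JZhang}. For a single automorphism of a threefold, Lesieutre \cite{Lesieutre} found constraints on the geometry and Lo Bianco \cite{LoBianco} on the spectrum. Oguiso \cite{Oguiso24} studied the Calabi--Yau case through contractions on which $c_2$ vanishes, as in \cite{SBW}. The first step of our proof, the existence of a big class in the hyperbolic part, is a case of results of J.~Xie \cite{Xie}.

%----------------------------------------------------------
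\section{Definitions and Statements of Results}
%----------------------------------------------------------

Throughout, $X$ is a smooth connected complex projective threefold and $f$ is a biregular automorphism of $X$.

\begin{definition}
Let $a$ be an ample class. The dynamical degrees of $f$ are
$$
d_i=\lim_{n\to\infty}\big((f^{n*}a)^i\cdot a^{3-i}\big)^{1/n},\qquad 0\le i\le 3 .
$$
We call $f$ cohomologically hyperbolic if $d_1\neq d_2$.
\end{definition}

One has $d_0=d_3=1$, $d_2(f)=d_1(f^{-1})$, $d_1\le d_2^2$ and $h_{top}(f)=\log\max(d_1,d_2)$. The degrees do not change under equivariant generically finite maps \cite{DN}.

\begin{definition}
The automorphism $f$ is a Kummer example if there are an abelian variety $A$, a finite group $G$ acting on $A$, an affine automorphism $f_A$ of $A$ normalizing $G$, and a birational morphism $p\colon X\to A/G$ that semiconjugates $f$ to the map induced by $f_A$.
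\end{definition}

We write $Z$ for the union of all irreducible curves and surfaces of $X$ that are periodic under $f$, and we put $U=X\setminus Z$.

\subsection{Classification}

\begin{maintheorem}\label{t.A}
Every cohomologically hyperbolic automorphism $f$ of a smooth projective threefold $X$ is a Kummer example. More precisely, $A$, $G$, $f_A$ and $p$ can be chosen so that:
\begin{enumerate}
\item $f_A$ is Anosov;
\item $G$ is cyclic of order $m\in\{1,2,3,4,6,7,9,14,18\}$, fixes the origin, and acts freely outside a finite set;
\item $Z$ is a proper algebraic subset, $p(Z)$ is finite, and $p$ is an isomorphism from $U$ onto the complement of $p(Z)$.
\end{enumerate}
\end{maintheorem}

There is no assumption on the canonical bundle; for instance, $X$ may be rational. All the listed orders occur. For $m\le 6$ take the cube of a suitable elliptic curve and a hyperbolic matrix of $SL(3,\Z)$. For $m\geq 7$ take $A=\C^3/\Z[e^{2\pi i/m}]$ and a real unit of infinite order. Then resolve $A/G$ equivariantly.

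\begin{corollary}\label{c.CY}
Suppose moreover that $K_X$ is trivial and $H^1(X,\mathcal O_X)=0$. Then $X$ is a crepant resolution of one of two varieties: the quotient of $(\C/\Z[e^{2\pi i/3}])^3$ by the scalar $e^{2\pi i/3}$, or the quotient of the Jacobian of the Klein quartic by the automorphism of order $7$ coming from the quartic.
\end{corollary}

\subsection{Lyapunov exponents}

Put $\chi_i=\frac12\log(d_i/d_{i-1})$ for $i=1,2,3$. For an affine map these are the Lyapunov exponents. In general, for a K\"ahler form $\omega$,
$$
\int_X\|\wedge^iDf^n\|^2\,\omega^3\le C\int_X f^{n*}\omega^i\wedge\omega^{3-i}=d_i^{\,n+o(n)} .
$$
By the Borel--Cantelli lemma, $\limsup\frac1n\log\|\wedge^iDf^n\|\le\chi_1+\dots+\chi_i$ Lebesgue almost everywhere. This is the analogue of the inequality of \cite{CT}. In contrast with the derived from Anosov case, it is never strict.

\begin{maintheorem}\label{t.B}
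Let $f$ be as in Theorem \ref{t.A}. Every ergodic measure that gives no mass to $Z$, and in particular every ergodic measure of positive entropy, has Lyapunov exponents $\chi_1,\chi_2,\chi_3$. The measure of maximal entropy is unique and is equivalent to Lebesgue measure.
\end{maintheorem}

\subsection{Commuting automorphisms}

Dinh and Sibony \cite{DS} proved that a free abelian group of automorphisms of a threefold, whose non-trivial elements all have positive entropy, has rank at most two. The next theorem describes the extremal case, including the rationally connected threefolds not covered by \cite{DQZhang}.

\begin{maintheorem}\label{t.C}
Let $\Gamma\simeq\Z^2$ be a group of automorphisms of a smooth projective threefold $X$ whose non-trivial elements have positive entropy. Then there is a birational morphism $X\to A/G$, with $A$ and $G$ as in Theorem \ref{t.A}, such that every element of $\Gamma$ is induced by an affine automorphism of $A$.
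\end{maintheorem}

\subsection{Positivity and stability}

We collect the known results that the proofs use. Let $N$ be the real N\'eron--Severi space of $X$ and $N_1$ its dual, the space of curve classes. The product of $x,y\in N$ is a class $xy\in N_1$. The spectral radius of $f^*$ is $d_1$ on $N$ and $d_2$ on $N_1$. Let $\M\subset N_1$ be the closed convex cone generated by products of two nef classes. Its elements are non-negative on pseudo-effective classes, and its non-zero elements are positive on big classes.

For a nef class $\theta\ne0$, endow $L_\theta=\theta N\subset N_1$ with the form $\langle\theta x,\theta y\rangle=\theta\cdot x\cdot y$. By the Hodge index theorem this form is non-degenerate with exactly one positive direction. In particular, for $u\neq 0$ and $v$ in $L_\theta$,
\begin{equation}\label{e.hodge}
\langle u,u\rangle\ge0,\quad\langle v,v\rangle\ge0,\quad\langle u,v\rangle=0
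\quad\Longrightarrow\quad v\in\R u .
\end{equation}
If $\theta$ is ample, the map $x\mapsto\theta x$ is injective.

For a nef and big class $H$, let $\Null(H)$ be the union of the irreducible subvarieties $V$ of positive dimension with $H^{\dim V}\cdot V=0$.

\begin{theorem}\label{t.pos}
\begin{enumerate}
\item \textup{(Siu, \cite[Theorem 2.2.15]{Laz})} If $x,y$ are rational nef classes and $x^3>3x^2\cdot y$, then $x-y$ is big.
\item \textup{(Nakamaye; \cite{ELMNP} for real classes)} If $H$ is nef and big and $a'$ is a sufficiently small ample class, then the stable base locus of any $\Q$-divisor of class $H-a'$ is $\Null(H)$.
\end{enumerate}
\end{theorem}

The slope of a torsion-free sheaf $F$ of rank $r$ with respect to $\gamma\in\M$ is $c_1(F)\cdot\gamma/r$. This defines $\gamma$-stability and $\gamma$-semistability, and Harder--Narasimhan filtrations exist for every $\gamma\in\M$ \cite{GKP}. Put $\Delta(F)=2rc_2(F)-(r-1)c_1(F)^2$.

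\begin{theorem}[Bogomolov; see \cite{Miyaoka, Langer}]\label{t.bog}
If $x,y$ are rational ample classes and $F$ is $xy$-semistable, then $\Delta(F)\cdot x\ge0$.
\end{theorem}

\begin{theorem}\label{t.UY}
\begin{enumerate}
\item \textup{(\cite{UY})} A vector bundle on a compact K\"ahler manifold that is stable for the K\"ahler class has a Hermite--Einstein metric.
\item \textup{(Uhlenbeck, Nakajima \cite{Nakajima})} Consider Hermite--Einstein connections on a complex manifold, relative to K\"ahler metrics that converge smoothly on compact sets to a K\"ahler metric. If their curvatures tend to $0$ in $L^2$, then they tend to $0$ locally uniformly. Moreover, up to unitary isomorphisms over an exhaustion, a subsequence converges smoothly on compact sets to a flat unitary connection.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.ext}
Let $Y$ be a normal complex space of dimension three, smooth outside a finite set $\Sigma$.
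\begin{enumerate}
\item \textup{(Levi; Grauert--Remmert \cite{GR})} Meromorphic functions and plurisubharmonic functions on $Y\setminus\Sigma$ extend to $Y$.
\item \textup{(\cite{SS})} Holomorphic $1$-forms on $Y\setminus\Sigma$ extend holomorphically to any resolution of $Y$.
\end{enumerate}
\end{theorem}

The last result follows from the product formula for dynamical degrees.

\begin{proposition}[\cite{DN, OT}]\label{p.prim}
If $d_1\neq d_2$, then no iterate of $f$ is semiconjugate, by a dominant rational map, to a rational self-map of a curve or of a surface.
\end{proposition}

%----------------------------------------------------------
\section{Proof of Results}
%----------------------------------------------------------

We deduce all three theorems from the next one.

\begin{theorem}\label{t.main}
Let $f$ be cohomologically hyperbolic.
\begin{enumerate}
\item The set $Z$ is a proper algebraic subset and $h_{top}(f|_Z)=0$. There is a morphism $p$ from $X$ onto a normal compact complex space $Y$ such that $p(Z)$ is finite and $p\colon U\to Y\setminus p(Z)$ is an isomorphism.
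\item There is a connected finite \'etale Galois cover of $U$ to which $f$ lifts and which carries a non-zero holomorphic $1$-form.
\end{enumerate}
\end{theorem}

Replacing $f$ by $f^{-1}$ if necessary, we assume that $d_1>d_2$. Then $d_2>1$. Fix an integral ample class $a$. Write
$$
N=N_0\oplus W,
$$
where the eigenvalues of $f^*$ have modulus $1$ on $N_0$ and modulus different from $1$ on $W$. Any linear form on $N$ that is fixed by an iterate of $f^*$ vanishes on $W$. This applies to $c_2(X)$, to $K_X^2$ and to the class of any periodic curve. Moreover,
\begin{equation}\label{e.neutral}
D^2\cdot w=0\qquad\text{for } D\in N_0,\ w\in W .
\end{equation}
Indeed, $D^2\cdot w=(f^{n*}D)^2\cdot f^{n*}w$ for all $n\in\Z$, and $f^{n*}D$ grows at most polynomially. The class $w$ is the sum of two classes that decay exponentially, one as $n\to+\infty$ and one as $n\to-\infty$.

By the Perron--Frobenius theorem for cones \cite{Birkhoff}, there are non-zero nef classes $\theta^\pm\in W$ with $f^*\theta^+=d_1\theta^+$ and $f^*\theta^-=d_2^{-1}\theta^-$.

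\subsection{A non-degenerate class in the hyperbolic part}

\begin{proposition}\label{p.H}
There are a nef and big class $H\in W$ and a proper invariant algebraic subset $Z_0\subset X$ such that:
\begin{enumerate}
\item $H\cdot C\ge a\cdot C$ for every irreducible curve $C\not\subset Z_0$;
\item if $S$ is a periodic surface with $H^2\cdot S=0$, then every class of $W$ is numerically trivial on $S$, and the return map on $S$ has zero entropy.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a_n=f^{n*}a+f^{-n*}a$, and write $a_n=b_n+w_n$ with $b_n\in N_0$ and $w_n\in W$. There are integers $t_n$, growing polynomially, such that $t_na-b_n$ is ample. Thus $w_n-(a_n-t_na)$ is ample. We show that $H=w_n$ works for large $n$.

\smallskip
\noindent\textbf{Claim 1:} $w_n$ is big for all large $n$.

On the one hand, $a_n^3\ge f^{n*}a\cdot(f^{-n*}a)^2=f^{2n*}a\cdot a^2=d_1^{\,2n+o(n)}$. On the other hand,
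$$
a_n^2\cdot a=a^2\cdot f^{-n*}a+a^2\cdot f^{n*}a+2\,f^{n*}a\cdot f^{-n*}a\cdot a\le (d_1d_2)^{n+o(n)} .
$$
Since $d_1>d_2$, Theorem \ref{t.pos}(1) shows that $a_n-t_na$ is big for large $n$.

\smallskip
\noindent\textbf{Claim 2:} There is a set $Z_0$ for which $w_n$ satisfies (1) for all large $n$.

Fix a big class $w\in W$ and write $w=\delta a+D$, with $\delta>0$ and $D$ an effective $\R$-divisor. Let $Z_0=\bigcap_{j\in\Z}f^{-j}(\supp D)$. This set is invariant, and by noetherianity it is the intersection over $|j|\le J$ for some $J$. If $C\not\subset Z_0$, there is $|j|\le J$ with $f^j(C)\not\subset\supp D$, and then $f^{j*}w\cdot C\ge\delta f^{j*}a\cdot C$. Viewing $C$ as a linear form on $N$, we get
$$
\|C|_W\|\ge c_1\,a\cdot C
$$
with $c_1>0$ independent of $C$. On effective curves the degree with respect to $a$ is comparable to the norm. As $f^*$ is hyperbolic on $W$, there are $c_2,c_3,\kappa>0$ with
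$$
a_n\cdot C\ge c_2\big(\|(f^n_*C)|_W\|+\|(f^{-n}_*C)|_W\|\big)\ge c_3e^{\kappa n}\|C|_W\| .
$$
Hence $w_n\cdot C\ge(c_1c_3e^{\kappa n}-t_n)\,a\cdot C\ge a\cdot C$ for large $n$, uniformly in $C$.

\smallskip
\noindent\textbf{Claim 3:} $w_n$ is nef on every periodic surface $S$, and satisfies (2).

The return map lifts to an automorphism $g$ of the minimal resolution $S'$ of the normalization of $S$. Split the N\'eron--Severi space of $S'$ as $N_0'\oplus W'$ in the same way as $N$. The pull-back to $S'$ maps $N_0$ to $N_0'$ and $W$ to $W'$.

If $W'=0$, then $W$ is numerically trivial on $S$, and $g$ has zero entropy by \cite{Gromov}. Otherwise, by the Hodge index theorem, $W'$ is orthogonal to $N_0'$ and is spanned by two nef isotropic classes $\eta^\pm$ with $\eta^+\cdot\eta^-=1$; see \cite{CantatSurvey}. The pull-back $x$ of $a_n$ is nef and big, so $x\cdot\eta^\pm>0$. The pull-back of $w_n$ is the $W'$-component of $x$, namely $(x\cdot\eta^-)\eta^++(x\cdot\eta^+)\eta^-$. It is nef and has positive square. This proves the claim.

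\smallskip
The components of $Z_0$ are periodic. So a curve in $Z_0$ is periodic or lies in a periodic surface, and in both cases $w_n$ is non-negative on it. With Claim 2, this shows that $w_n$ is nef.
\end{proof}

\begin{lemma}\label{l.neutral}
If $D\in N_0$ and $H\in W$ is nef, then $DH=0$ in $N_1$.
\end{lemma}

\begin{proof}
We have $D\theta^+=d_1^{-n}f^{n*}\big((f^{-n*}D)\,\theta^+\big)$. The right side has norm at most $(d_2/d_1)^{n+o(n)}$, so $D\theta^+=0$.

Let $H\in W$ be nef and big. In $L_H$, the vector $H\theta^+$ is non-zero and has non-negative square. The vector $HD$ is orthogonal to it, and is isotropic by \eqref{e.neutral}. By \eqref{e.hodge},
$$
HD=c\,H\theta^+
$$
for a number $c=c(D,H)$, linear in $D$. If $H'\in W$ is also nef and big, then
$$
c(D,H)\,\theta^+\cdot H\cdot H'=D\cdot H\cdot H'=c(D,H')\,\theta^+\cdot H\cdot H',
$$
and $\theta^+\cdot H\cdot H'>0$. So $c=c(D)$ does not depend on $H$. Applying $f^*$ gives $c(f^*D)=d_1c(D)$. Since $d_1$ is not an eigenvalue on $N_0$, we get $c=0$.

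Finally, by Proposition \ref{p.H} every nef class of $W$ is a limit of nef and big classes of $W$.
\end{proof}

\begin{proposition}\label{p.contract}
Item (1) of Theorem \ref{t.main} holds. Moreover, there is a rational nef and big class $H\in W$ with the following properties.
\begin{enumerate}
\item There is a birational morphism $\pi\colon X'\to X$ from a smooth projective threefold, which is an isomorphism over $U$, such that $\pi^*H=b+E$. Here $b$ is ample, $E$ is an effective $\R$-divisor with support $\pi^{-1}(Z)$, and $\pi^*H$ is numerically trivial on this support.
\item Every $D\in N$ with $DH=0$ is a linear combination of the classes of the surfaces contained in $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ and $Z_0$ be given by Proposition \ref{p.H}. The class of a periodic surface $S$ lies in $N_0$, so $H^2\cdot S=0$ by Lemma \ref{l.neutral}. Hence $W$ is numerically trivial on all periodic curves and surfaces, and $Z\subset\Null(H)$.

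Conversely, let $S\not\subset Z_0$ be an irreducible surface. The restriction to $S$ of a nef class is a limit of positive multiples of irreducible curves not contained in $Z_0$. Therefore $H^2\cdot S\ge H\cdot a\cdot S\ge a^2\cdot S>0$. So $\Null(H)\subset Z_0$. It follows that $Z=\Null(H)$ is the union of the components of positive dimension of $Z_0$. Automorphisms of curves have zero entropy, so $h_{top}(f|_Z)=0$ by Proposition \ref{p.H}(2).

A class $H'\in W$ close to $H$ is big, is trivial on $Z$, and satisfies $H'\cdot C\ge\frac12a\cdot C$ for irreducible curves $C\not\subset Z$. So it is nef, and $\Null(H')=Z$ by the same argument. We prove (1) and (2) for any of these classes, which we denote again by $H$.

By Theorem \ref{t.pos}(2), for some small ample class $a'$, a multiple of a $\Q$-divisor of class $H-a'$ has base locus $Z$. Let $\pi$ be a log resolution of its base ideal, obtained by blowing up over $Z$. Then $\pi^*(H-a')$ is the sum of a nef class and of an effective divisor with support $\pi^{-1}(Z)$. Also, $\pi^*a'$ is the sum of an ample class and of an effective $\pi$-exceptional divisor. This gives (1).

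The divisor $-E$ is ample on $\supp E$, and this remains true for a nearby divisor with rational coefficients. By Grauert's criterion \cite{Grauert}, the connected components of $\supp E$ can be contracted to points of a normal complex space $Y$. The contraction is constant on the fibers of $\pi$, so it descends to $p\colon X\to Y$. This proves Theorem \ref{t.main}(1).

For (2), write $E=\sum e_jE_j$ with $e_j>0$. Let $P$ be the space of classes $D$ on $X'$ with $D\,\pi^*H=0$. It contains the $E_j$. For the Lorentzian form $b\cdot x\cdot y$, the space $P$ is orthogonal to $\pi^*H$, which has positive square. So this form is negative definite on $P$. Suppose that $D\in P$ satisfies $b\cdot D\cdot E_j=0$ for all $j$. The Hodge index theorem on the surface $E_j$ gives $D^2\cdot E_j\le0$. Hence
$$
b\cdot D^2=\pi^*H\cdot D^2-\sum e_j\,D^2\cdot E_j\ge0,
$$
and $D=0$. Thus the $E_j$ span $P$. Pulling back a class to $X'$ and pushing it forward again gives (2).

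By (2) and Lemma \ref{l.neutral}, $N_0$ is spanned by the classes of the surfaces in $Z$. So the characteristic polynomial of $f^*|_{N_0}$ is rational, and so is the complementary factor, whose kernel is $W$. Hence $W$ is a rational subspace, and we may choose $H$ rational.
\end{proof}

From now on $H$, $\pi$, $b$ and $E$ are as in Proposition \ref{p.contract}. Choose a smooth closed $(1,1)$-form $\eta_H$ in the class $H$ and a K\"ahler form $\beta$ in the class $b$. There is a function $\psi$, smooth on $U$ and with logarithmic poles along $E$, such that
\begin{equation}\label{e.form}
\pi^*\eta_H+dd^c\psi=\beta+[E].
\end{equation}
The restriction of $\beta$ to $U$ is the non-degenerate closed form announced in the introduction.

\subsection{The tangent bundle is semistable}

For $\gamma\in\M$ define
$$
\dg(\gamma)=\sup\{c_1(F)\cdot\gamma:\ F\subset T_X \text{ a coherent subsheaf}\}\ge0 .
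$$
A torsion-free sheaf embeds in a direct sum of line bundles of class $la$, for some $l>0$. Then $l(\operatorname{rk}F)a-c_1(F)$ is effective for each of its subsheaves $F$. In particular,
\begin{equation}\label{e.bound}
\dg(\gamma)\le C\,a\cdot\gamma .
\end{equation}
The function $\dg$ is subadditive, positively homogeneous and lower semicontinuous. Since $f^*T_X\simeq T_X$, it satisfies $\dg(f^*\gamma)=\dg(\gamma)$.

If $\theta\in W$ is nef, then $K_X\theta=0$ by Lemma \ref{l.neutral}, and $\Delta(T_X)\cdot\theta=0$. So for nef $x$, the bundle $T_X$ is $\theta x$-semistable if and only if $\dg(\theta x)=0$. The next two lemmas adapt to nef classes the known fact that semistability does not depend on the polarization when the discriminant vanishes; compare \cite{Langer}.

\begin{lemma}\label{l.bog}
Let $\theta\in W$ and $x\in N$ be nef, with $\theta\cdot x^2>0$. Suppose that $T_X$ has a filtration with torsion-free $\theta x$-semistable quotients $G_i$ of ranks $r_i$. Put $v_i=\theta c_1(G_i)/r_i\in L_\theta$. Then $\sum r_i\langle v_i,v_i\rangle\ge0$.
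\end{lemma}

\begin{proof}
If a sheaf $F$ of rank $r$ is filtered with quotients $F_i$ of ranks $s_i>0$, additivity of the Chern character gives
\begin{equation}\label{e.delta}
\frac{\Delta(F)}{r}=\sum_i\frac{\Delta(F_i)}{s_i}-\sum_is_i\xi_i^2,
\qquad \xi_i=\frac{c_1(F_i)}{s_i}-\frac{c_1(F)}{r}.
\end{equation}
Apply this to $T_X$ and intersect with $\theta$. It remains to show that $\Delta(F)\cdot\theta\ge0$ for every $\theta x$-semistable torsion-free sheaf $F$.

Take rational classes $\theta_j\to\theta$ and $x_j\to x$ with $\theta_j-\theta$ and $x_j-x$ ample. The class $\theta_jx_j-\theta x$ lies in $\M$ and tends to $0$. By the argument for \eqref{e.bound}, the largest $\theta_jx_j$-slope of a subsheaf of $F$ exceeds the slope of $F$ by $o(1)$. So the classes $\xi_i$ of the Harder--Narasimhan filtration of $F$ for $\theta_jx_j$ satisfy $\theta_j\cdot x_j\cdot\xi_i\to0$. By the Hodge index theorem,
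$$
\theta_j\cdot\xi_i^2\le\frac{(\theta_j\cdot x_j\cdot\xi_i)^2}{\theta_j\cdot x_j^2}\longrightarrow0 .
$$
Theorem \ref{t.bog} and \eqref{e.delta} now give $\Delta(F)\cdot\theta_j\ge-o(1)$.
\end{proof}

For a nef class $\theta\neq0$, the classes $\theta x$ with $x$ ample form an open convex cone in $L_\theta$. Let $C_\theta\subset\M$ be its closure.

\begin{lemma}\label{l.walls}
Let $\theta\in W$ be nef and non-zero. If $\dg(\gamma_0)=0$ for some $\gamma_0\in C_\theta$ with $\langle\gamma_0,\gamma_0\rangle>0$, then $\dg$ vanishes on $C_\theta$.
\end{lemma}

\begin{proof}
By lower semicontinuity it suffices to treat $\gamma_1=\theta x$ with $x$ ample. Put $\gamma_t=(1-t)\gamma_0+t\gamma_1$. For $0<t\le1$ this class lies in the interior of $C_\theta$, so it is the product of $\theta$ and an ample class. For $0\le t\le 1$ it has positive square, so the quadratic form
$$
v\longmapsto 2\,\frac{\langle v,\gamma_t\rangle^2}{\langle\gamma_t,\gamma_t\rangle}-\langle v,v\rangle
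$$
is positive definite on $L_\theta$, uniformly in $t$.

Suppose that $\dg(\gamma_t)>0$, so that $t>0$. Take the Harder--Narasimhan filtration of $T_X$ for $\gamma_t$, with $v_i$ as in Lemma \ref{l.bog}. The slopes are $\mu_i=\langle v_i,\gamma_t\rangle$, and the largest one is $\mu_1>0$. Since $\sum r_i\mu_i=0$, we have $|\mu_i|\le2\mu_1$. Summing the quadratic form over the $v_i$ with weights $r_i$ and using Lemma \ref{l.bog}, we obtain $\|v_1\|\le C\mu_1$. Therefore
$$
\langle v_1,\gamma_s\rangle\ge\mu_1(1-C'|s-t|),
$$
with $C'$ independent of $s$ and $t$. The left side is the $\gamma_s$-slope of a subsheaf of $T_X$. So $\dg(\gamma_s)>0$ for all $s\in[0,1]$ with $|s-t|<1/C'$. After finitely many steps we get $\dg(\gamma_0)>0$, a contradiction.
\end{proof}

\begin{proposition}\label{p.semi}
The bundle $T_X$ is $H^2$-semistable.
\end{proposition}

\begin{proof}
Let $\theta$ be $\theta^+$ or $\theta^-$, so that $f^*\theta=\lambda\theta$ with $\lambda\neq1$. We first show that $\dg$ vanishes on $C_\theta$. The map $f^*$ preserves $L_\theta$ and $C_\theta$, and multiplies the Lorentzian form by $\lambda$. So $g=\lambda^{-1/2}f^*$ is an isometry of $L_\theta$.

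Suppose that all eigenvalues of $g$ have modulus $1$. For $\gamma\in C_\theta$ and $n\in\Z$,
$$
\lambda^{-n/2}\dg(\gamma)=\dg(g^n\gamma)\le C\,a\cdot g^n\gamma .
$$
The right side grows at most polynomially in $|n|$, so $\dg(\gamma)=0$.

Otherwise both $g$ and $g^{-1}$ have spectral radius larger than $1$. By \cite{Birkhoff}, $C_\theta$ contains two non-proportional eigenvectors $\gamma^\pm$, say $f^*\gamma^\pm=s^\pm\gamma^\pm$ with $s^\pm>0$. Since $H\cdot\gamma^\pm>0$ and $H\in W$, we have $s^\pm\ne1$. From $s^\pm\dg(\gamma^\pm)=\dg(\gamma^\pm)$ we get $\dg(\gamma^\pm)=0$, and so $\dg(\gamma^++\gamma^-)=0$. By \eqref{e.hodge} the class $\gamma^++\gamma^-$ has positive square. Lemma \ref{l.walls} shows that $\dg$ vanishes on $C_\theta$.

In particular $\dg(H\theta^\pm)=0$. So $\dg$ vanishes at $\gamma_0=H(\theta^++\theta^-)\in C_H$. As $\theta^+$ and $\theta^-$ are not proportional, \eqref{e.hodge} applied in $L_a$ gives $\theta^+\theta^-\neq0$. Hence $\langle\gamma_0,\gamma_0\rangle\ge2H\cdot\theta^+\cdot\theta^->0$. Applying Lemma \ref{l.walls} with $\theta=H$ gives $\dg(H^2)=0$.
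\end{proof}

\subsection{The tangent bundle is not stable}

By Theorem \ref{t.ext}(1) and the compactness of $Y$, every plurisubharmonic function on $U$ is constant, and every meromorphic function on $U$ is rational.

\begin{lemma}\label{l.degree}
Let $L$ be a line bundle on $X$ and $V$ a flat unitary bundle on $U$. If there is a non-zero holomorphic map $\sigma\colon L|_U\to V$, then $c_1(L)\cdot H^2\le0$.
\end{lemma}

\begin{proof}
Fix a smooth metric on $L$ with Chern form $\eta_L$, and put $u=\log|\sigma|$. Then $dd^cu\ge\eta_L$ on $U$.

Let $y\in p(Z)$, and let $\tau_1,\dots,\tau_k$ generate the coherent sheaf $p_*L$ near $y$. The functions $\log|\sigma(\tau_j)|$ are plurisubharmonic on a punctured neighborhood of $y$, so they are bounded above near $y$. The sections $\tau_j$ have no common zero outside $Z$. By the Nullstellensatz, $\max_j|\tau_j|\ge ce^{M\psi}$ near $p^{-1}(y)$ for some $c,M>0$. Thus $u+M\psi$ is bounded above on $U$ if $M$ is large.

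By \eqref{e.form}, on $X'\setminus\supp E$ we have
$$
dd^c(u+M\psi)+M(\pi^*\eta_H-\beta)-\pi^*\eta_L\ge0 .
$$
As $u+M\psi$ is bounded above, this inequality extends to $X'$. So $ME-\pi^*c_1(L)$ is pseudo-effective. Intersecting with $(\pi^*H)^2$, which is zero on $E$, proves the lemma.
\end{proof}

The next proof takes a limit of Hermite--Einstein metrics along degenerating K\"ahler forms, a method that goes back to Bando and Siu \cite{BS}.

\begin{proposition}\label{p.notstable}
The bundle $T_X$ is not $H^2$-stable.
\end{proposition}

\begin{proof}
Assume that it is stable.

\smallskip
\noindent\textbf{Claim 1:} There are a flat unitary bundle $V$ of rank $3$ on $U$ and a non-zero holomorphic map $s\colon T_U\to V$.

Since $H$ is rational, there is $\delta>0$ with $c_1(F)\cdot H^2\le-\delta$ for all subsheaves $F\subset T_X$ of rank $1$ or $2$. By \eqref{e.bound}, $T_X$ is stable for the ample class $H_j=H+a/j$ when $j$ is large.

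Let $\omega$ be a K\"ahler form in the class $a$, and choose smooth functions $u_j$ such that $\eta_H+\omega/j+dd^cu_j$ is K\"ahler. Replace $u_j$ by the regularized maximum of $\psi$ and $u_j-C_j$, for a large constant $C_j$. It is smooth on $X$, because $\psi\to-\infty$ along $Z$. We obtain K\"ahler forms $\omega_j$ in the class $H_j$ that are equal to $\beta+\omega/j$ on open sets exhausting $U$.

Let $h_j$ be a Hermite--Einstein metric on $T_X$ for $\omega_j$, with curvature $R_j$. Its Einstein constant is proportional to $K_X\cdot H_j^2/H_j^3$. The Chern--Weil formula gives
$$
\int_X|R_j|^2\,\omega_j^3=c\,\big(2c_2(X)-K_X^2\big)\cdot H_j+c'\,\frac{(K_X\cdot H_j^2)^2}{H_j^3},
$$
with universal constants $c,c'$. The right side tends to $0$. By Theorem \ref{t.UY}(2), $R_j\to0$ locally uniformly on $U$. Along a subsequence there are isometries $s_j\colon(T_X,h_j)\to V$, defined over an exhaustion of $U$, that carry the Chern connections to connections converging to a flat one.

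We measure $|s_j|$ using a fixed metric $h$ on $T_X$. Embed a neighborhood in $Y$ of each $y\in p(Z)$ as a closed analytic subset of a ball $\{|z|<2\}$, with $y=0$, the neighborhoods being disjoint. Let $K\subset U$ be the complement of the sets $\{|z|<1\}$. Multiplying $h_j$ by a constant does not change its connection, so we may assume that $\max_K|s_j|=1$.

Fix $0<r<1$. On $\{r\le|z|\le1\}$ the curvatures of $h$ and $h_j$ are uniformly bounded for large $j$. So $\log|s_j|+C_r|z|^2$ is plurisubharmonic there, with $C_r$ independent of $j$. Let $z_0\in Y$ with $r\le|z_0|<1$, and cut $Y$ with the complex affine hyperplane through $z_0$ orthogonal to $z_0$. This section has positive dimension at each point and lies in $\{|z|\ge r\}$. The maximum principle on it gives $|s_j(z_0)|\le e^{C_r}$.

Thus the $s_j$ are locally bounded on $U$. They are holomorphic for $\bar\partial$-operators that converge smoothly. By elliptic estimates a subsequence converges locally uniformly to a holomorphic map $s$, and $\max_K|s|=1$.

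\smallskip
\noindent\textbf{Claim 2:} Any non-zero holomorphic map $s'$ from $T_U$ to a flat unitary bundle $V'$ has generic rank $3$.

Suppose that the generic rank is $r\in\{1,2\}$. In a rational frame of $T_X$, the ratios of the Pl\"ucker coordinates of $\ker s'$ are meromorphic functions on $U$, so they are rational. Hence $\ker s'$ extends to a saturated subsheaf $F\subset T_X$. The map $\wedge^rs'$ induces a non-zero map $\det(T_X/F)|_U\to\wedge^rV'$, first outside a set of codimension two and then everywhere by Hartogs' theorem. By Lemma \ref{l.degree}, $c_1(T_X/F)\cdot H^2\le0$. This contradicts stability, since $K_X\cdot H^2=0$.

\smallskip
\noindent\textbf{Claim 3:} There are a Hermitian metric $h_\infty$ on $T_U$ and a constant $c>0$ with $f^*h_\infty=c\,h_\infty$.

By Proposition \ref{p.contract}(2), $K_X$ is numerically equivalent to a $\Q$-divisor supported on $Z$. So $K_X|_U$ has a flat Hermitian metric. For this metric $|\det s|^2$ is plurisubharmonic on $U$, hence constant, and it is non-zero by Claim 2. Thus $s$ is an isomorphism. Let $h_\infty$ be the flat metric that it induces on $T_U$.

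The differential $Df$ is a holomorphic section of the flat unitary bundle $\operatorname{Hom}(T_U,f^*T_U)$. Its squared norm is plurisubharmonic, hence constant. So its entries in local flat unitary frames are constant, that is, $Df$ is parallel. The eigenspaces of $(Df)^*Df$ are then parallel subbundles. If there were more than one, the orthogonal projection onto one of them would contradict Claim 2. This proves Claim 3.

\smallskip
Since $h_{top}(f)>0$, there is an ergodic measure $\nu$ of positive entropy. We have $\nu(U)=1$ because $h_{top}(f|_Z)=0$. Almost every orbit returns infinitely often to a compact subset of $U$, on which $h_\infty$ and $h$ are comparable. By Claim 3, all Lyapunov exponents of $\nu$ are equal to $\frac12\log c$. But Ruelle's inequality, applied to $f$ and to $f^{-1}$, shows that $\nu$ has a positive and a negative exponent. This is a contradiction.
\end{proof}

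We need some notation for covers. Let $\widetilde U\to U$ be a connected finite \'etale Galois cover with group $G$, and let $\tilde f$ be a lift of $f$. Let $\widetilde X$ be a functorial resolution of the normalization of $X$ in $\widetilde U$. It is a smooth projective threefold containing $\widetilde U$, on which $G$ and $\tilde f$ act biregularly. The dynamical degrees of $\tilde f$ are those of $f$. Let $\widetilde X\to\widetilde Y\to Y$ be the Stein factorization. Then $\widetilde Y$ is normal, $\widetilde Y\setminus\widetilde U$ is finite, and $Y=\widetilde Y/G$.

\begin{proof}[Proof of Theorem \ref{t.main}]
Item (1) was proved in Proposition \ref{p.contract}. If $X$ has a non-zero holomorphic $1$-form, the trivial cover satisfies (2). So we assume that $H^1(X,\mathcal O_X)=0$. Numerically trivial line bundles on $X$ are then torsion.

By Propositions \ref{p.semi} and \ref{p.notstable}, there is a saturated subsheaf $F\subset T_X$ of rank $r\in\{1,2\}$ with $c_1(F)\cdot H^2=0$. Both $F$ and $T_X/F$ are $H^2$-semistable of slope zero. Apply Lemma \ref{l.bog} with $\theta=x=H$. The vectors $v_1,v_2$ are orthogonal to $H^2$, and the form is negative definite on the orthogonal complement of $H^2$. So $v_1=v_2=0$, that is, $c_1(F)H=0$.

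By Proposition \ref{p.contract}(2), there is $k\ge1$ such that the $k$-th powers of $\det F$ and of $K_X$ are trivial on $U$. Let $\widetilde U$ be the cover defined by $\pi_1(U)\to H_1(U,\Z/k\Z)$. The kernel is a characteristic subgroup, so $f$ lifts. On $\widetilde U$ both line bundles become trivial. In particular $\wedge^2T_{\widetilde U}\simeq\Omega^1_{\widetilde U}$, and the inclusion of $F$ gives a non-zero section of $\wedge^rT_{\widetilde U}$. If $r=2$, this is the required $1$-form.

If $r=1$, we have a non-zero vector field on $\widetilde U$. It extends to $\widetilde Y$ by normality, so the identity component $\Aut^0(\widetilde Y)$ is non-trivial. As $\widetilde Y$ is Moishezon, this group acts meromorphically and has a meromorphic quotient map, whose general fibers are orbit closures \cite{Fujiki}. The group is normalized by $\tilde f$, so the quotient map is equivariant. By Proposition \ref{p.prim} the quotient is not a surface. Hence the general orbit has dimension at least two, and $\widetilde U$ carries two generically independent vector fields. Their exterior product gives a non-zero $1$-form.
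\end{proof}

\subsection{Proof of Theorem \ref{t.A}}

Take the cover given by Theorem \ref{t.main}. By Theorem \ref{t.ext}(2), $\widetilde X$ has a non-zero holomorphic $1$-form. So its Albanese map $\alpha\colon\widetilde X\to A$ is not constant. It is equivariant, hence generically finite onto its image by Proposition \ref{p.prim}. In particular the Kodaira dimension of $\widetilde X$ is non-negative. It is not $3$, since $\tilde f$ has infinite order. It is not $1$ or $2$, since the Iitaka fibration is equivariant. So it is $0$, and by Kawamata's theorem \cite{Kawamata} $\alpha$ is surjective with connected fibers. Thus $\alpha$ is birational. The group $G$ acts on $A$, and $\tilde f$ induces an affine automorphism $f_A$ with the same dynamical degrees as $f$.

A nef and big class on $A$ is ample. Proposition \ref{p.contract}, applied to $f_A$, therefore shows that $f_A$ has no periodic curve or surface. So $\alpha(\widetilde X\setminus\widetilde U)$ is finite, and $\alpha$ factors through $\widetilde Y$. The exceptional locus of $\alpha$ is a union of periodic subvarieties of positive dimension, so it does not meet $\widetilde U$. Hence $\widetilde Y\to A$ is finite and bimeromorphic, and so it is an isomorphism. This gives $Y=A/G$ and item (3).

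Let $\alpha_1,\alpha_2,\alpha_3$ be the eigenvalues of the linear part of $f_A$, by decreasing modulus. Then
\begin{equation}\label{e.eigen}
d_i=|\alpha_1\cdots\alpha_i|^2 .
\end{equation}
From $d_1>d_2>1$ we get $|\alpha_1|>1>|\alpha_2|\ge|\alpha_3|$. This is item (1).

The translations in $G$ form a subgroup normalized by $G$ and by $f_A$. Dividing $A$ by it, we may assume that $G$ contains no non-trivial translation. Some iterate $f_A^l$ commutes with $G$, so the linear action of $G$ preserves the eigenline of $\alpha_1$. Suppose that the linear part $g_0$ of some $g\in G$ has the eigenvalue $1$. The identity component of $\ker(g_0-\mathrm{id})$ is then a non-zero abelian subvariety, invariant under the linear part of $f_A^l$. By Proposition \ref{p.prim} it is $A$, and so $g=\mathrm{id}$.

Thus $G$ acts faithfully on a line, and it is cyclic, say of order $m$. Each $g\ne\mathrm{id}$ has a finite non-empty set of fixed points. We take a fixed point of a generator as the origin. All eigenvalues of the generator on $H^1(A,\Q)\simeq\Q^6$ are primitive $m$-th roots of unity. So $\varphi(m)$ divides $6$, where $\varphi$ is Euler's function. This gives item (2). \qed

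\begin{proof}[Proof of Corollary \ref{c.CY}]
The holomorphic volume form of $X$ gives a $G$-invariant volume form on $A$. So $G\subset SL(3,\C)$ and $p$ is crepant. We have $m\neq1$ because $H^1(X,\mathcal O_X)=0$. The order $m$ is odd, since otherwise $G$ would contain $-\mathrm{id}$.

Put $\zeta=e^{2\pi i/m}$. A generator has eigenvalues $\zeta^{e_1},\zeta^{e_2},\zeta^{e_3}$, where the $e_i$ are prime to $m$ and their sum is divisible by $m$. If $m=7$ or $9$, the six residues $\pm e_i$ are distinct. For $m=9$ the $e_i$ would be congruent modulo $3$, so they would be $\pm\{1,4,7\}$, whose sum is not divisible by $9$. Up to changing the generator, what remains is $(1,1,1)$ with $m=3$ and $(1,2,4)$ with $m=7$. In both cases $\Z[\zeta]$ is a principal ideal domain. So the period lattice is a free $\Z[\zeta]$-module, and the pair $(A,G)$ is unique. The two pairs in the statement have these eigenvalues.
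\end{proof}

\subsection{Proof of Theorem \ref{t.B}}

A $G$-invariant flat metric on $A$ induces a metric on $U$ minus a finite set. In this metric the singular values of $Df^n$ are those of the linear part of $f_A^n$. The finite set is in fact empty, because the images of the fixed points of non-trivial elements of $G$ are singular points of $A/G$. Let $\nu$ be an ergodic measure with $\nu(Z)=0$. Its exponents can be computed along the returns to a compact subset of $U$, where this metric is comparable to a smooth metric on $X$. So they are $\log|\alpha_i|$, which equals $\chi_i$ by \eqref{e.eigen}. An ergodic measure of positive entropy gives no mass to $Z$, since $h_{top}(f|_Z)=0$.

Invariant measures on $U$ lift to $G$-invariant and $f_A$-invariant measures on $A$ with the same entropy. Haar measure is the unique measure of maximal entropy of the affine Anosov map $f_A$. Its image is therefore the unique measure of maximal entropy of $f$. It has a positive smooth density on $U$. \qed

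\subsection{Proof of Theorem \ref{t.C}}

By \cite{DS}, there are nef classes $c_1,c_2,c_3\in H^{1,1}(X,\R)$ with $c_1\cdot c_2\cdot c_3>0$ and homomorphisms $\tau_i\colon\Gamma\to\R$ with $g^*c_i=e^{\tau_i(g)}c_i$. Then $\tau_1+\tau_2+\tau_3=0$. The class $c_1+c_2+c_3$ is nef and big, so
$$
\log d_1(g)=\max_i\tau_i(g),\qquad \log d_2(g)=-\min_i\tau_i(g).
$$
Hence $\tau=(\tau_1,\tau_2,\tau_3)$ is injective. Its image is discrete, because automorphisms of bounded entropy have only finitely many characteristic polynomials on $H^2(X,\Z)$. So $\tau(\Gamma)$ is a lattice in the plane $\{\tau_1+\tau_2+\tau_3=0\}$, and there is $f\in\Gamma$ with $\tau_i(f)\ne0$ for all $i$. The middle one of these three numbers is $\log d_2(f)-\log d_1(f)$. Thus $f$ is cohomologically hyperbolic.

Let $p\colon X\to A/G$ be given by Theorem \ref{t.A}. The group $\Gamma$ commutes with $f$, so it preserves $Z$ and acts on $A/G$. The fundamental group of the smooth locus of $A/G$ is $\Lambda\rtimes G$, where $\Lambda$ is the period lattice. The subgroup $\Lambda$ is characteristic, since it consists of the identity and the elements of infinite order. So each element of $\Gamma$ lifts to an automorphism of the complement of a finite subset of $A$. As $A$ is the normalization of $A/G$ in this cover, the lift extends to an automorphism of $A$, which is necessarily affine. \qed

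\begin{thebibliography}{99}

\bibitem{BS} S.~Bando and Y.-T.~Siu, Stable sheaves and Einstein--Hermitian metrics, in \emph{Geometry and Analysis on Complex Manifolds}, World Scientific, 1994.

\bibitem{Birkhoff} G.~Birkhoff, Linear transformations with invariant cones, \emph{Amer. Math. Monthly} 74 (1967).

\bibitem{CantatSurvey} S.~Cantat, Dynamics of automorphisms of compact complex surfaces, in \emph{Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014.

\bibitem{CantatICM} S.~Cantat, Automorphisms and dynamics: a list of open problems, in \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.

\bibitem{CD} S.~Cantat and C.~Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{CZ} S.~Cantat and A.~Zeghib, Holomorphic actions, Kummer examples, and Zimmer program, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).

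\bibitem{CT} J.~S.~Costa and A.~Tahzibi, Rigidity of Lyapunov exponents for derived from Anosov diffeomorphisms, arXiv:2310.06657.

\bibitem{DN} T.-C.~Dinh and V.-A.~Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, \emph{Comment. Math. Helv.} 86 (2011).

\bibitem{DS} T.-C.~Dinh and N.~Sibony, Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte, \emph{Duke Math. J.} 123 (2004).

\bibitem{ELMNP} L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye and M.~Popa, Restricted volumes and base loci of linear series, \emph{Amer. J. Math.} 131 (2009).

\bibitem{FT} S.~Filip and V.~Tosatti, Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics, \emph{Amer. J. Math.} 143 (2021).

\bibitem{Fujiki} A.~Fujiki, On automorphism groups of compact K\"ahler manifolds, \emph{Invent. Math.} 44 (1978).

\bibitem{Ghys} \'E.~Ghys, Holomorphic Anosov systems, \emph{Invent. Math.} 119 (1995).

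\bibitem{Grauert} H.~Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, \emph{Math. Ann.} 146 (1962).

\bibitem{GR} H.~Grauert and R.~Remmert, Plurisubharmonische Funktionen in komplexen R\"aumen, \emph{Math. Z.} 65 (1956).

\bibitem{GKP} D.~Greb, S.~Kebekus and T.~Peternell, Movable curves and semistable sheaves, \emph{Int. Math. Res. Not.} (2016).

\bibitem{Gromov} M.~Gromov, On the entropy of holomorphic maps, \emph{Enseign. Math.} 49 (2003).

\bibitem{Jang} S.~Jang, Kummer rigidity for hyperk\"ahler automorphisms, \emph{J. Mod. Dyn.} 20 (2024).

\bibitem{Kawamata} Y.~Kawamata, Characterization of abelian varieties, \emph{Compositio Math.} 43 (1981).

\bibitem{Langer} A.~Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} 159 (2004).

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{Lesieutre} J.~Lesieutre, Some constraints on positive entropy automorphisms of smooth threefolds, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

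\bibitem{LoBianco} F.~Lo Bianco, On the cohomological action of automorphisms of compact K\"ahler threefolds, \emph{Bull. Soc. Math. France} 147 (2019).

\bibitem{Miyaoka} Y.~Miyaoka, The Chern classes and Kodaira dimension of a minimal variety, in \emph{Algebraic Geometry, Sendai 1985}, Adv. Stud. Pure Math. 10, 1987.

\bibitem{Nakajima} H.~Nakajima, Compactness of the moduli spaces of Yang--Mills connections in higher dimensions, \emph{J. Math. Soc. Japan} 40 (1988).

\bibitem{OguisoICM} K.~Oguiso, Some aspects of explicit birational geometry inspired by complex dynamics, in \emph{Proceedings of the ICM}, Seoul, 2014.

\bibitem{Oguiso24} K.~Oguiso, Automorphisms of Calabi--Yau threefolds from algebraic dynamics and the second Chern class, preprint, 2024.

\bibitem{OT} K.~Oguiso and T.~T.~Truong, Explicit examples of rational and Calabi--Yau threefolds with primitive automorphisms of positive entropy, \emph{J. Math. Sci. Univ. Tokyo} 22 (2015).

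\bibitem{Saghin} R.~Saghin, Volume growth and entropy for $C^1$ partially hyperbolic diffeomorphisms, \emph{Discrete Contin. Dyn. Syst.} 34 (2014).

\bibitem{SBW} N.~I.~Shepherd-Barron and P.~M.~H.~Wilson, Singular threefolds with numerically trivial first and second Chern classes, \emph{J. Algebraic Geom.} 3 (1994).

\bibitem{SS} D.~van Straten and J.~Steenbrink, Extendability of holomorphic differential forms near isolated hypersurface singularities, \emph{Abh. Math. Sem. Univ. Hamburg} 55 (1985).

\bibitem{UY} K.~Uhlenbeck and S.-T.~Yau, On the existence of Hermitian--Yang--Mills connections in stable vector bundles, \emph{Comm. Pure Appl. Math.} 39 (1986).

\bibitem{Xie} J.~Xie, Numerical action for endomorphisms, preprint, 2025.

\bibitem{Yomdin} Y.~Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\bibitem{DQZhang} D.-Q.~Zhang, $n$-dimensional projective varieties with the action of an abelian group of rank $n-1$, \emph{Trans. Amer. Math. Soc.} 368 (2016).

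\bibitem{JZhang} J.~Zhang, Codimension-one holomorphic Anosov diffeomorphisms, arXiv:2609.37695.

\end{thebibliography}

\end{document}
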